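\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\X}{\mathfrak X}
\newcommand{\m}{\mathfrak m}
\newcommand{\K}{\mathcal K}
\newcommand{\Su}{\mathcal S}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\modu}{\text{-}\mathrm{mod}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\add}{add}

\title{\bfseries Composition factors and the second\\ Brauer--Thrall conjecture}
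\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the second Brauer--Thrall conjecture for Artin algebras whose semisimple quotient is separable over the residue field of the base ring. These include all finite rings and all Artin algebras with perfect residue field, also in mixed characteristic. In particular, such an algebra has finite representation type if and only if there is a uniform bound on the number of indecomposable modules with the same composition factors.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $R$ be a commutative artinian local ring with maximal ideal $\m$ and residue field $k$, and let $A\ne0$ be an Artin $R$-algebra with radical $J(A)$. Every Artin algebra is a finite product of algebras of this kind. The composition multiplicities of a finitely generated $A$-module $M$ form a vector $[M]\in K_0(A)$. For $n\ge1$, let $\mu_A(n)$ be the largest number of pairwise nonisomorphic indecomposable modules of composition length at most $n$ that share one vector. This number may be infinite. Property $\X$, that indecomposable modules are determined by their composition factors, says that $\mu_A(n)=1$ for all $n$.

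Auslander, Reiten and Smal{\o} conjectured that $\X$ forces finite representation type \cite[p.~409, Conjecture~(4)]{ARS}. This was recently proved by Chen, Chen, Wen and Xia \cite{CCWX}, and independently by Le and Zhu \cite{LZ}. Both proofs begin by deducing from $\X$ that the primitive corners of $A$ are Nakayama algebras whose radicals annihilate the off-diagonal components. Many representation-finite algebras have neither this structure nor property $\X$. The condition shared by all of them is that $\mu_A$ is bounded, and it is natural to ask whether this already suffices.

The expected answer is much stronger. Recall that a \emph{generic module} is an indecomposable module of infinite length which has finite length over its endomorphism ring. We use the second Brauer--Thrall conjecture in the following form; see \cite{CB92} for the formulation with generic modules.

\begin{conjecture}
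A representation-infinite Artin $R$-algebra has a generic module. If $k$ is infinite, it has infinitely many indecomposable modules of length $d$ for infinitely many $d$.
\end{conjecture}

For algebras over an algebraically closed field, the second assertion goes back to Nazarova and Roiter \cite{NR}. It was proved by Bautista \cite{Bau} and Bongartz \cite{Bon85}, using multiplicative bases \cite{BGRS}, and it extends to infinite perfect fields. Bongartz later obtained representation embeddings for split algebras over any field \cite{Bon}. The general case is recorded as open in \cite{Sch}. Recent work on the related conjectures about Auslander--Reiten components \cite{CT} and about large indecomposable modules \cite{En} also assumes a perfect or algebraically closed ground field.

All these results need a ground field. None of them applies, for instance, to an algebra of characteristic $p^2$. To our knowledge the strongest earlier result in this direction for such rings is the theorem of \cite{CCWX,LZ}. In \cite{CCWX} the algebra is replaced by one over $k$, but the replacement depends on $\X$. Our main result needs neither a ground field nor $\X$.

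\begin{theorem}\label{main}
Let $A$ be a representation-infinite Artin $R$-algebra such that $A/J(A)$ is a separable $k$-algebra.
\begin{enumerate}
\item[\textup{(1)}] If $k$ is infinite, there are infinitely many vectors in $K_0(A)$ each of which is the class of $|k|$ pairwise nonisomorphic indecomposable modules.
\item[\textup{(2)}] If $k$ is finite, there is $c>1$ such that $\mu_A(n)\ge c^n$ for all large $n$.
\item[\textup{(3)}] $A$ has a generic module.
\end{enumerate}
\end{theorem}

The separability assumption is automatic when $k$ is perfect. The exponential order of growth in (2) is optimal, since the Kronecker algebra over $\mathbb F_q$ has $O(q^{n/2})$ indecomposable modules of length at most $n$. The theorem immediately gives the following characterization.

\begin{corollary}\label{cor}
Suppose that $A/J(A)$ is separable over $k$; for example, $A$ is finite or $k$ is perfect. The following are equivalent.
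\begin{enumerate}
\item[\textup{(1)}] $A$ has finite representation type.
\item[\textup{(2)}] The number of indecomposable modules with given composition factors is uniformly bounded.
\item[\textup{(3)}] Every $\mu_A(n)$ is finite, and $\liminf_{n\to\infty}\mu_A(n)^{1/n}=1$.
\end{enumerate}
\end{corollary}

For these algebras, the hypothesis $\mu_A=1$ of \cite{CCWX,LZ} is thus weakened to subexponential growth, and the implication becomes an equivalence. If $R$ contains a field, then $A$ is a $k$-algebra and Theorem~\ref{main} follows from \cite{Bon} by separable descent. The new case is that of mixed characteristic. We do not settle the case where $A/J(A)$ is inseparable, which requires $k$ to be imperfect. There the conjecture remains open, and we do not improve on \cite{CCWX,LZ}.

The proof is a reduction to algebras over fields. After an unramified extension of $R$ and passage to a quotient, there is a minimal ideal $I$ such that $A/I$ is representation-finite. The $A$-modules are then classified by subspaces in the values of a functor on $(A/I)\modu$. This functor is annihilated by $\m$, although the category $(A/I)\modu$ is not. We reduce the coefficients of the almost split relations of $A/I$ modulo $\m$, keeping their terms of higher order. The resulting category turns out to be the module category of a $k$-algebra, with morphism spaces of the same lengths, and it carries the same functor. A one-dimensional extension of this algebra then has the same indecomposable modules as $A$.

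The passage from a minimal ideal to a subspace problem is classical \cite{NR,GR}. Presenting module categories by mesh relations goes back to Riedtmann and to Bongartz and Gabriel \cite{BG}. We control the higher-order terms by a theorem of Igusa and Todorov \cite{IT}. The final descent and count follow \cite[Section~4.1]{CCWX}.

Section~\ref{sec:prelim} contains the required facts on Artin algebras, subspace categories and almost split sequences. The reduction is carried out in Section~\ref{sec:red}, and Theorem~\ref{main} is deduced in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Artin algebras}

Apart from generic modules and the bimodule in Theorem~\ref{bongartz}, modules are finitely generated left modules. Maps are composed from right to left, and $\ell_R$ denotes length over $R$. Additive categories are $R$-linear, Hom-finite and Krull--Schmidt. For an object $X$, put
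\[
 \Delta(X)=\End(X)/J(\End(X)).
\]
An indecomposable object is \emph{split} if $\Delta(X)=k$. An algebra is \emph{split} if its simple modules are split. We write $\K/\m$ for the category with the objects of $\K$ and the morphism spaces $\K(X,Y)/\m\K(X,Y)$.

Following \cite{GR}, we call a functor an \emph{epivalence} if it is full and dense and its kernel lies in the radical. An epivalence induces a bijection on isomorphism classes, compatible with direct sums, and preserves $\Delta$. A full and dense functor which annihilates no nonzero object is an epivalence.

An \emph{unramified extension} of $R$ is a commutative local $R$-algebra $R'$, free of finite rank $h$, such that $k'=R'/\m R'$ is a separable field extension of $k$. Every finite separable extension of $k$ arises in this way, by lifting the minimal polynomial of a primitive element. A tower of unramified extensions is unramified.

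\begin{lemma}\label{unram}
Let $R'$ be an unramified extension of rank $h$, and put $A'=R'\otimes_RA$.
\begin{enumerate}
\item[\textup{(1)}] $A'/J(A')\cong k'\otimes_kA/J(A)$, and $\Delta(R'\otimes_RM)\cong k'\otimes_k\Delta(M)$ for every $A$-module $M$.
\item[\textup{(2)}] Every indecomposable $A'$-module $N$ is a summand of $R'\otimes_RM$ for some indecomposable summand $M$ of ${}_AN$. A given $M$ arises from at most $h$ isomorphism classes of modules $N$.
\item[\textup{(3)}] $A$ is representation-finite if and only if $A'$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal $R'\otimes_RJ(A)$ is nilpotent, and the quotient by it is semisimple because $k'/k$ is separable. The same argument applies to $\End_{A'}(R'\otimes_RM)=R'\otimes_R\End_A(M)$. This gives (1).

The separability idempotent of $k'\otimes_kk'$ lifts to $R'\otimes_RR'$ and splits the multiplication map onto $R'$. Hence $N$ is a summand of $R'\otimes_RN$. On the other hand, $R'\otimes_RM\cong M^h$ as $A$-modules. The Krull--Schmidt theorem now gives (2) and (3).
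\end{proof}

\subsection{Subspace categories}

\begin{definition}
Let $F:\K\to k\modu$ be an $R$-linear functor and $F^0\subseteq F$ a subfunctor. The category $\Su(F,F^0)$ has as objects the pairs $(X,V)$, where $X\in\K$ and $V\subseteq F(X)$ is a subspace with $V\cap F^0(X)=0$. A morphism $(X,V)\to(X',V')$ is a morphism $f:X\to X'$ with $F(f)V\subseteq V'$. We call $\Su(F,F^0)$ \emph{discrete} if, for each $X$, the pairs $(X,V)$ fall into finitely many isomorphism classes.
\end{definition}

Let $A$ be basic and split, and let $I\subseteq J(A)$ be a minimal nonzero ideal. Then $J(A)I=0=IJ(A)$ and $\ell_R(I)=1$, so $I=Ie$ for a primitive idempotent $e$. Put
\[
 C=A/I,\qquad P=Ae/I,\qquad N=J(A)e,\qquad T=Ae/N.
\]
The modules $P$, $N$ and $T$ are $C$-modules, and $P$ is the projective cover of the simple $C$-module $T$. Let
\[
 N\xrightarrow{\ \pi\ }\rad P\xrightarrow{\ \iota\ }P
\]
be the projection, whose kernel is $I$, and the inclusion. For $X\in C\modu$, set $F(X)=\Ext^1_A(T,X)$. This is a $k$-vector space because $\m T=0$. Since $\Hom_A(Ae,X)=\Hom_C(P,X)$, there is an exact sequence
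\begin{equation}\label{eq:F}
 0\to\Hom_C(T,X)\to\Hom_C(P,X)\xrightarrow{(\iota\pi)^*}\Hom_C(N,X)\to F(X)\to0.
\end{equation}
Let $F^0(X)\subseteq F(X)$ consist of the classes of the maps $N\to X$ which factor through $\pi$, that is, which vanish on $I$. All maps in the image of $(\iota\pi)^*$ have this property.

\begin{lemma}\label{subspace}
There is an epivalence $A\modu\to\Su(F,F^0)$. If it sends $M$ to $(X,V)$, then $[M]=[X]+(\dim_kV)[T]$.
\end{lemma}

\begin{proof}
For an $A$-module $M$, put $M_0=\{x\in M\mid Ix=0\}$. This submodule is a $C$-module and contains $J(A)M$ and $(1-e)M$. Thus $M/M_0$ is a direct sum of copies of $T$.

Consider any exact sequence
\[
 0\to X\to M\to T\otimes_kW\to0
\]
with $X\in C\modu$. Its class is a linear map $\varphi:W\to F(X)$. For $w\in W$, lift the corresponding map $T\to T\otimes_kW$ to a map $Ae\to M$. The restriction of the lift to $N$ represents $\varphi(w)$. Hence $\varphi(w)\in F^0(X)$ precisely when the image of the lift lies in $M_0$. It follows that $X=M_0$ if and only if $\varphi^{-1}(F^0(X))=0$.

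Taking $X=M_0$ therefore defines a dense functor $M\mapsto(M_0,\im\varphi)$, and $\varphi$ is injective. A morphism of pairs determines a map between the spaces $W$ which is compatible with the extension classes, so it extends to a module homomorphism. Thus the functor is full. It annihilates no nonzero module, and the formula for $[M]$ is clear.
\end{proof}

The next two statements are needed only when $k$ is imperfect. Proposition~\ref{allsplit} is a special case of Crawley-Boevey's theorem on rings of finite representation type \cite{CB93}. We give a proof by the usual matrix reductions, since we need the conclusion as a statement about $k$-algebras.

\begin{lemma}\label{splitsub}
Suppose that $k$ is infinite, that the indecomposable objects of $\K$ are split, and that $\Su(F,F^0)$ is discrete. Then the indecomposable objects of $\Su(F,F^0)$ are split.
\end{lemma}

\begin{proof}
Let $(X,V)$ be indecomposable. We use induction, for all such categories at once, first on $\dim V$ and then on the number of indecomposable summands of $X$. The case $V=0$ is clear. Otherwise, replace $\K$ by $\add X$, so that $F$ has finite length. Choose subfunctors $F^0\subseteq F_2\subset F_1\subseteq F$ such that $F_1/F_2$ is simple, $V\cap F_2(X)=0$ and $V_1:=V\cap F_1(X)\ne0$.

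\smallskip\noindent\emph{Case 1: $V_1\ne V$.}
By induction, the indecomposable objects of $\K'=\add(X,V_1)\subseteq\Su(F_1,F^0)$ are split. On $\K'$ define
\[
 F'(Z,U)=F(Z)/U,\qquad F'^0(Z,U)=F_1(Z)/U.
\]
The functor $\Su(F',F'^0)\to\Su(F,F^0)$ given by $((Z,U),W/U)\mapsto(Z,W)$ is fully faithful, because $U=W\cap F_1(Z)$. Hence $\Su(F',F'^0)$ is discrete. The pair $(X,V)$ is the image of an object with subspace $V/V_1$, and the induction hypothesis applies.

\smallskip\noindent\emph{Case 2: $V_1=V$.}
The functor $F_1/F_2$ is nonzero on exactly one indecomposable object $Y$, where it has dimension one. Fix $y\in F_1(Y)\setminus F_2(Y)$. Then $y$ generates the $\End(Y)$-module $F_1(Y)$. Otherwise some $z\in F_2(Y)$ would be linearly independent of $y$ in the top of this module. Automorphisms of $Y$ act on the top by scalars, so the pairs $(Y,k(y+cz))$ with $c\in k$ would be pairwise nonisomorphic. Let $G\subseteq F_1$ be the subfunctor generated by $y$. Then $\bar F=F_1/G$ vanishes on $Y$, and we regard it as a functor on the quotient category $\K/[Y]$.

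For a linear map $\psi:k^d\to F_1(Z)$, put
\[
 \Theta(\psi)=\bigl(Y^d\oplus Z,\ \{(v_1y,\dots,v_dy,\psi(v))\mid v\in k^d\}\bigr)\in\Su(F,F^0).
\]
Since $V$ embeds in $(F_1/F_2)(X)$ and $y$ generates $F_1(Y)$, we have $(X,V)\cong\Theta(\psi)$ for some $\psi$. Using morphisms $Y^d\to Z$, we may alter $\psi$ by any map with values in $G(Z)$. Indecomposability therefore leaves two possibilities. Either $(X,V)\cong(Y,ky)$, which is split, or $Z$ has no summand $Y$ and the induced map $\bar\psi:k^d\to\bar F(Z)$ is injective.

On the full subcategory of all $\Theta(\psi)$ with the last two properties, $\Theta(\psi)\mapsto(Z,\im\bar\psi)$ defines a dense functor to $\Su(\bar F,0)$. A morphism between two such images, represented by $g:Z\to Z'$, determines a matrix $b$ with $\bar F(g)\bar\psi=\bar\psi'b$. The map $b\oplus g$ becomes a morphism $\Theta(\psi)\to\Theta(\psi')$ after adding a suitable component $Y^d\to Z'$. Thus the functor is full. For any morphism $\Theta(\psi)\to\Theta(\psi')$, the component $Y^d\to Y^{d'}$ equals $b$ modulo the radical, as one sees by applying $F_1/F_2$. So the kernel of the functor lies in the radical, and it is an epivalence. Hence $\Su(\bar F,0)$ is discrete. As $Z$ has fewer summands than $X$, the induction hypothesis applies.
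\end{proof}

\begin{proposition}\label{allsplit}
If $k$ is infinite and $A$ is basic, split and representation-finite, then every indecomposable $A$-module is split.
\end{proposition}

\begin{proof}
This is clear if $J(A)=0$. Otherwise choose a minimal ideal $I\subseteq J(A)$. By induction on length, the indecomposable $A/I$-modules are split. The category $\Su(F,F^0)$ of Lemma~\ref{subspace} is discrete, since $A$ has finitely many modules of each length. Apply Lemma~\ref{splitsub}.
\end{proof}

\subsection{Almost split sequences}

Let $C$ be a representation-finite Artin $R$-algebra, and let $\rad$ denote the radical of $C\modu$, which is nilpotent. Put
\[
 \G_n(Z,X)=\rad^n(Z,X)/\rad^{n+1}(Z,X),\qquad \G_{-1}=0.
\]
Since $\m\rad^n\subseteq\rad^{n+1}$, these spaces form a graded $k$-category $\G$. For every indecomposable $X$, fix a complex
\[
 \tau X\xrightarrow{f_X}E_X\xrightarrow{g_X}X .
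\]
If $X$ is not projective, this is the almost split sequence. If $X$ is projective, then $\tau X=0$ and $g_X$ is the inclusion of $\rad X$. For an indecomposable injective $Y$, let $u_Y:Y\to E^Y=Y/\soc Y$ be the projection.

We use the radical layers theorem of Igusa and Todorov \cite{IT} together with its dual; see also \cite{Iy}.

\begin{lemma}\label{layers}
For every module $Z$ and every $n\ge1$, these maps induce exact sequences
\begin{align*}
 &0\to\G_{n-2}(Z,\tau X)\to\G_{n-1}(Z,E_X)\to\G_n(Z,X)\to0 &&(X\text{ indecomposable}),\\
 &0\to\G_{n-2}(X,Z)\to\G_{n-1}(E_X,Z)\to\G_n(\tau X,Z)\to0 &&(X\text{ also nonprojective}),\\
 &0\to\G_{n-1}(E^Y,Z)\to\G_n(Y,Z)\to0 &&(Y\text{ indecomposable injective}).
\end{align*}
\end{lemma}

\section{Reduction to finite-dimensional algebras}\label{sec:red}

We first replace a representation-finite algebra by a $k$-algebra. A bijection between indecomposable modules would not suffice for the next step. We also need a functor which compares the morphisms modulo $\m$.

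\begin{proposition}\label{model}
Let $C$ be a basic representation-finite Artin $R$-algebra whose indecomposable modules are split. There are a basic split finite-dimensional $k$-algebra $C'$, a bijection $X\mapsto X'$ between the isomorphism classes of $C$-modules and of $C'$-modules, and a $k$-linear epivalence
\[
 \Phi:C'\modu\longrightarrow(C\modu)/\m,\qquad \Phi(X')=X,
\]
such that the bijection matches the indecomposable projective modules and
\begin{equation}\label{eq:hom}
 \dim_k\Hom_{C'}(Z',X')=\ell_R\Hom_C(Z,X)\qquad\text{for all }Z,X.
\end{equation}
In particular, the bijection matches the simple modules and preserves composition multiplicities.
\end{proposition}

\begin{proof}
The proof has three steps.

\smallskip\noindent\emph{(1) Construction of a $k$-category $\D$.}

Fix representatives of the indecomposable $C$-modules, and write each $E_X$ as a direct sum of them. Let $Q$ be the quiver whose vertices are these representatives and whose arrows ending in $X$ are the components $\alpha:s(\alpha)\to X$ of $g_X$. As all indecomposable modules are split, the arrows give a basis of $\G_1$. Since $\rad$ is nilpotent, every morphism between vertices is an $R$-linear combination of paths. For a radical morphism, paths of positive length suffice.

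Express the components of each $f_X$ and each $u_Y$ in this way, and reduce the coefficients modulo $\m$. This gives matrices $\widetilde f_X$ and $\widetilde u_Y$ over the path category $kQ$. Their linear parts represent $f_X$ and $u_Y$ in $\G_1$. Regarding $g_X$ as a row of arrows, put
\[
 r_X=g_X\widetilde f_X\in kQ(\tau X,X).
\]
Let $\mathfrak a$ be the arrow ideal of $kQ$, and choose $L\ge1$ with $\rad^L=0$. Let $\mathfrak b$ be the ideal generated by $\mathfrak a^{L+1}$ and all $r_X$. Define $\D$ to be the additive hull of $kQ/\mathfrak b$.

The image of $r_X$ in $(C\modu)/\m$ is the class of $g_Xf_X=0$. We therefore obtain a full functor
\[
 \D\longrightarrow(C\modu)/\m
\]
which is the identity on vertices. It is an epivalence.

\smallskip\noindent\emph{(2) The morphism spaces of $\D$.}

Let $\mathcal M$ be the quotient of $kQ$ by the quadratic parts of the $r_X$. There is a surjection $\mathcal M\to\G$ on the vertices, bijective in degree zero. For $n\ge1$, the space $\mathcal M_n(Z,X)$ is the cokernel of $\mathcal M_{n-2}(Z,\tau X)\to\mathcal M_{n-1}(Z,E_X)$. By Lemma~\ref{layers}, $\G$ satisfies the same recursion. Hence $\mathcal M\cong\G$ by induction on $n$.

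The graded category $\gr\D$ for the $\mathfrak a$-adic filtration is a quotient of $\mathcal M$. Thus there is a surjection
\begin{equation}\label{eq:surj}
 \G\longrightarrow\gr\D .
\end{equation}
Write $c(Z,X)=\ell_R\Hom_C(Z,X)$ and $c'(Z,X)=\dim_k\D(Z,X)$. Then $c'\le c$ by \eqref{eq:surj}. Also $\G_L=0$ gives $\mathfrak a^L\subseteq\mathfrak b$, and therefore
\[
 \mathfrak b(Z,X)=r_X\,kQ(Z,\tau X)+\sum_{\alpha:\,s(\alpha)\to X}\alpha\,\mathfrak b(Z,s(\alpha)).
\]
Since $\mathfrak a(Z,X)=\bigoplus_\alpha\alpha\,kQ(Z,s(\alpha))$, it follows that
\begin{equation}\label{eq:right}
 \D(Z,\tau X)\to\D(Z,E_X)\to\rad_\D(Z,X)\to0
\end{equation}
is exact.

Extend $c$ and $c'$ bilinearly to the free abelian group on the vertices, and consider the elements $\rho_X=X-E_X+\tau X$ of this group. For vertices $Z$ and $X$, the defining property of $g_X$ and the sequence \eqref{eq:right} give, respectively,
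\[
 c(Z,\rho_X)=\delta_{Z,X},\qquad c'(Z,\rho_X)\ge\delta_{Z,X}.
\]
The first equality says that two square matrices are mutually inverse. Multiplying them in the other order gives $W=\sum_Xc(X,W)\rho_X$ for every vertex $W$. The coefficients are nonnegative, so
\[
 c'(Z,W)=\sum_Xc(X,W)\,c'(Z,\rho_X)\ge c(Z,W).
\]
Thus $c'=c$, and \eqref{eq:surj} is an isomorphism.

For a vertex $X$, let $S_X$ and $S^X$ be the simple contravariant and covariant functors on $\D$ at $X$. The maps $\widetilde f_X$, $g_X$ and $\widetilde u_Y$ give complexes
\begin{align}
 &0\to\D(-,\tau X)\to\D(-,E_X)\to\D(-,X)\to S_X\to0,\label{eq:r1}\\
 &0\to\D(X,-)\to\D(E_X,-)\to\D(\tau X,-)\to S^{\tau X}\to0,\label{eq:r2}\\
 &0\to\D(E^Y,-)\to\D(Y,-)\to S^Y\to0,\label{eq:r3}
\end{align}
where $X$ is nonprojective and $Y$ is injective. Their associated graded complexes are exact by Lemma~\ref{layers}. The filtrations are finite, so the complexes themselves are exact.

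\smallskip\noindent\emph{(3) Identification of $\D$ with a module category.}

Let $U\in\D$ be the sum of the projective vertices, and put
\[
 C'=\End_\D(U)^{\mathrm{op}},\qquad H=\D(U,-):\D\to C'\modu .
\]
The algebra $C'$ is basic and split, and its indecomposable projective modules are the images of the projective vertices. Since $c'=c$, the module $HX$ has the same composition multiplicities as $X$. In particular, every simple $C'$-module lies in the image of $H$.

We show that $H$ is fully faithful. Fix $Z\in\D$ and consider the natural map
\[
 \eta:\D(-,Z)\longrightarrow\Hom_{C'}(H-,HZ).
\]
It is bijective at $U$. Hence the composition factors of its kernel and cokernel are functors $S_X$ with $X$ nonprojective. For such $X$, computing with the resolution \eqref{eq:r1} and using \eqref{eq:r2} gives
\[
 \Hom(S_X,\D(-,Z))=0=\Ext^1(S_X,\D(-,Z)).
\]
Thus $\eta$ is a split monomorphism. By adjunction, its target has no nonzero subfunctor which vanishes at $U$. So $\eta$ is an isomorphism.

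To see that $H$ is dense, let $M$ be a $C'$-module and put $\Lambda=\Hom_{C'}(H-,M)$. We claim that $\Tor_1^\D(\Lambda,S^Y)=0$ for every vertex $Y$.

If $Y$ is not injective, write $Y=\tau X$. By \eqref{eq:r2}, the group in question is the middle homology of $\Lambda(X)\to\Lambda(E_X)\to\Lambda(\tau X)$. It vanishes because $H\tau X\to HE_X\to HX\to0$ is exact, by \eqref{eq:r1} evaluated at $U$.

If $Y$ is injective, then by \eqref{eq:r3} the group is the kernel of $\Lambda(E^Y)\to\Lambda(Y)$. Full faithfulness and \eqref{eq:r3} show that the cokernel of $H\widetilde u_Y$ has no nonzero map to any $HZ$. In particular it has no simple quotient. So $H\widetilde u_Y$ is surjective, and the kernel vanishes.

The claim shows that $\Lambda$ is projective. Hence $\Lambda\cong\D(-,Z)$ for some $Z$, and $M\cong\Lambda(U)\cong HZ$.

Thus $H$ is an equivalence. We put $X'=HX$ and let $\Phi$ be a quasi-inverse of $H$ followed by the functor of Step~(1). Equality \eqref{eq:hom} is the equality $c'=c$.
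\end{proof}

We now extend the replacement across a minimal ideal. The algebra $A$ in the next theorem may be representation-infinite.

\begin{theorem}\label{transfer}
Let $A$ be a basic split Artin $R$-algebra, and let $I\subseteq J(A)$ be a minimal nonzero ideal. Suppose that $A/I$ is representation-finite and that its indecomposable modules are split. Then there are a basic split $k$-algebra $B$ with $\dim_kB=\ell_R(A)$ and a bijection between the isomorphism classes of $A$-modules and of $B$-modules which preserves direct sums, composition multiplicities and the $k$-algebras $\Delta(M)$.
\end{theorem}

\begin{proof}
We use the notation $C,P,N,T,\pi,\iota,F,F^0$ introduced before Lemma~\ref{subspace}. Take $C'$ and $\Phi$ from Proposition~\ref{model}.

\smallskip\noindent\emph{(1) Lifting $\pi$ and $\iota$.}

Let $S$ be a simple $C$-module. The module $\Hom_C(X,S)$ is annihilated by $\m$, so $\Phi$ gives a surjection $\Hom_{C'}(X',S')\to\Hom_C(X,S)$. It is bijective by \eqref{eq:hom}. Likewise, $\Phi$ gives a bijection $\Hom_{C'}(S',X')\to\Hom_C(S,X)$.

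A homomorphism $g$ is surjective if and only if $\Hom(g,S)$ is injective for all simple $S$. It is injective if and only if $\Hom(S,g)$ is injective for all simple $S$. Consequently, if $\Phi(g')$ is the class of a surjective or an injective map, then $g'$ has the same property.

Since $\Phi$ is full, we can choose maps
\[
 N'\xrightarrow{\ \pi'\ }(\rad P)'\xrightarrow{\ \iota'\ }P'
\]
whose images are the classes of $\pi$ and $\iota$. Then $\pi'$ is surjective and $\iota'$ is injective. Lengths are preserved, so $\ker\pi'$ has dimension one and $\im\iota'$ has codimension one. As $P'$ is indecomposable projective, $\im\iota'=\rad P'$. The top of $P'$ is $T'$.

\smallskip\noindent\emph{(2) Construction of $B$.}

Write $P'=C'e'$ for a primitive idempotent $e'$, and consider the vector space
\[
 B=ke'\oplus N'\oplus C'(1-e').
\]
For $x=ce'+n+b\in B$, put
\[
 x^\circ=ce'+n\in B,\qquad \sigma(x)=ce'+\iota'\pi'(n)+b\in C'.
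\]
Define a multiplication on $B$ by
\[
 x\cdot(ce'+n+b)=c\,x^\circ+\sigma(x)n+\sigma(x)b .
\]
Since $\sigma(x^\circ)=\sigma(x)e'$ and $\iota'\pi'$ is $C'$-linear, we have $\sigma(xy)=\sigma(x)\sigma(y)$. For $y=ce'+n+b$ and $z=c_1e'+n_1+b_1$, both $(xy)z$ and $x(yz)$ equal
\[
 cc_1x^\circ+c_1\sigma(x)n+\sigma(x)\sigma(y)n_1+\sigma(x)\sigma(y)b_1 .
\]
Thus $B$ is an associative $k$-algebra, with identity $e'+(1-e')$.

By Step~(1), $\sigma:B\to C'$ is surjective. Its kernel $I'=\ker\pi'$ is a one-dimensional ideal of square zero, and $I'=I'e'$. Hence $B$ is basic and split, and $\dim_kB=\ell_R(C)+1=\ell_R(A)$. Moreover $J(B)e'=N'$, and the map $N'\to P'$ induced by $\sigma$ is $\iota'\pi'$.

\smallskip\noindent\emph{(3) Comparison of the subspace categories.}

Let $F_B$ and $F_B^0$ be the functors on $C'\modu$ attached to $(B,I')$. By Step~(2), $F_B(X')$ is the cokernel of
\[
 (\iota'\pi')^*:\Hom_{C'}(P',X')\to\Hom_{C'}(N',X'),
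\]
and $F_B^0(X')$ consists of the classes of the maps which factor through $\pi'$.

Since $\m$ annihilates $F(X)$, the functor $F$ is defined on $(C\modu)/\m$, and $F(X)$ is also the cokernel of $(\iota\pi)^*$ computed in that category. Therefore $\Phi$ induces a natural surjection
\[
 F_B(X')\longrightarrow F(X),
\]
which maps $F_B^0(X')$ onto $F^0(X)$. Compare the exact sequence \eqref{eq:F} with its analogue for $B$. Their first three terms have the same lengths, by \eqref{eq:hom}. So the surjection is bijective, and
\[
 (F_B,F_B^0)\cong(F\Phi,F^0\Phi).
\]

Let $\overline\Su$ be the subspace category of $(F,F^0)$ formed over $(C\modu)/\m$. The functor $\Phi$ and reduction modulo $\m$ induce the two inner epivalences in
\[
 B\modu\longrightarrow\Su(F_B,F_B^0)\longrightarrow\overline\Su\longleftarrow\Su(F,F^0)\longleftarrow A\modu .
\]
The outer ones come from Lemma~\ref{subspace}. This gives the bijection and shows that it preserves direct sums and $\Delta$. Composition multiplicities are preserved by the formula in Lemma~\ref{subspace} and by Proposition~\ref{model}.
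\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

For algebras over fields we rely on the following theorem of Bongartz \cite[Theorem~6(i) and the following remark]{Bon}, which is also used in \cite[Section~4.1]{CCWX}.

\begin{theorem}\label{bongartz}
Let $K$ be a field and $B$ a basic, split, representation-infinite finite-dimensional $K$-algebra. There is a $B$-$K[t]$-bimodule $Z$, free of finite rank over $K[t]$, such that $Z\otimes_{K[t]}-$ sends finite-dimensional indecomposable modules to indecomposable modules and reflects their isomorphism classes.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
\noindent\emph{(1) A family over an unramified extension.}

Since $A/J(A)$ is separable, it is split by a finite separable extension $k'$ of $k$. Let $R'$ be an unramified extension with residue field $k'$. By Lemma~\ref{unram}, the $R'$-algebra $A'=R'\otimes_RA$ is split and representation-infinite. Among the representation-infinite quotients of its basic algebra, choose one of minimal length and call it $A_1$. It is not semisimple, so there is a minimal nonzero ideal $I\subseteq J(A_1)$. The algebra $A_1/I$ is representation-finite.

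If $k$ is infinite, all indecomposable $A_1/I$-modules are split by Proposition~\ref{allsplit}. If $k$ is finite, the rings $\Delta(X)$ of these modules are finitely many finite fields. In that case we enlarge $R'$ so that $k'$ contains all of them, and extend scalars in $A'$, $A_1$ and $I$. By Lemma~\ref{unram}, $A_1$ remains basic, split and representation-infinite, and $A_1/I$ remains representation-finite. The ideal $I$ still has length one, and now all indecomposable $A_1/I$-modules are split.

In both cases Theorem~\ref{transfer} applies to $A_1$ over $R'$. The resulting $k'$-algebra $B$ is representation-infinite. Take $Z$ as in Theorem~\ref{bongartz}, of rank $r$. For an indecomposable $k'[t]$-module $U$ of dimension $m$, let $N_U$ be the $A'$-module corresponding to $Z\otimes_{k'[t]}U$. It is indecomposable of composition length $rm$, and it determines $U$ up to isomorphism. If $U$ is simple, the field $\End(U)$ embeds in $\Delta(Z\otimes_{k'[t]}U)\cong\Delta(N_U)$, so
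\begin{equation}\label{eq:delta}
 \dim_{k'}\Delta(N_U)\ge m .
\end{equation}

\smallskip\noindent\emph{(2) Descent to $A$.}

Put $h=[k':k]$, and let $a$ be the largest $k'$-dimension of a simple $A'$-module. Then $rm\le\ell_{R'}(N_U)\le arm$. By Lemma~\ref{unram}, we can choose an indecomposable summand $M_U$ of ${}_AN_U$ such that $N_U$ is a summand of $R'\otimes_RM_U$. Thus
\begin{equation}\label{eq:len}
 rm\le\ell_R(M_U)\le harm ,
\end{equation}
and $U\mapsto M_U$ is at most $h$-to-one on isomorphism classes. If $A$ has $s$ simple modules, then for fixed $m$ the vector $[M_U]$ takes at most $(harm+1)^s$ values.

\smallskip\noindent\emph{(3) Infinite fields.}

Suppose that $k$ is infinite. For fixed $m$, the modules $U=k'[t]/(t-\lambda)^m$ with $\lambda\in k'$ yield $|k|$ pairwise nonisomorphic modules $M_U$. Their classes lie in a finite set, so one class occurs $|k|$ times. By \eqref{eq:len}, modules in this class have $R$-length at least $rm$. Letting $m$ grow proves assertion~(1).

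\smallskip\noindent\emph{(4) Finite fields.}

Suppose that $|k'|=q$ is finite. There are at least $q^m/(2m)$ monic irreducible polynomials $f\in k'[t]$ of degree $m$. Taking $U=k'[t]/(f)$, we obtain
\[
 \mu_A(harm)\ge\frac{q^m}{2mh\,(harm+1)^s}\qquad(m\ge1).
\]
Since $\mu_A$ is nondecreasing, assertion~(2) holds for every $c$ with $1<c<q^{1/(har)}$.

\smallskip\noindent\emph{(5) Generic modules.}

Let $U$ be a simple $k'[t]$-module. By \eqref{eq:delta}, the length of $N_U$ over the local ring $\End_{A'}(N_U)$ is
\[
 \ell_{R'}(N_U)/\dim_{k'}\Delta(N_U)\le ar .
\]
The length of a module over its endomorphism ring does not increase under restriction of scalars or passage to a direct summand. Hence $M_U$ has length at most $ar$ over $\End_A(M_U)$. There are infinitely many simple $k'[t]$-modules, so $A$ has infinitely many indecomposable finitely generated modules of bounded length over their endomorphism rings. By a theorem of Crawley-Boevey \cite[9.6]{CB92}, an Artin algebra with this property has a generic module. This proves assertion~(3).
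\end{proof}

\end{document}
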